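\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\av}{\operatorname{av}}
\newcommand{\id}{\mathrm{id}}

\title{Length of Random Superpatterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A permutation is a $k$-superpattern if it contains every permutation of length $k$ as a pattern. Miller constructed $k$-superpatterns of length $(1/2+o(1))k^2$, the value that Eriksson, Eriksson, Linusson and W\"astlund had conjectured to be optimal. Alon conjectured instead that a random permutation of length $(1/4+\varepsilon)k^2$ is a $k$-superpattern with high probability. He and Kwan proved that a random permutation of length $O(k^2\log\log k)$ suffices.

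We disprove both conjectures and show that the random threshold has order $k^2$. With high probability, a random permutation of length $0.4992k^2$ is a $k$-superpattern, while one of length $(1/4+\delta)k^2$ is not, for some absolute constant $\delta>0$.
\end{abstract}

\section{Introduction}

A universality problem asks for one small host that contains every member of a large family. A random host is a natural candidate, but it is hard to analyse when the family is too large for a union bound. This paper concerns such a problem for permutations.

A permutation $\sigma$ \emph{contains} a permutation $\pi$, called a \emph{pattern}, if some subsequence of $\sigma$ is in the same relative order as $\pi$. We call $\sigma$ a \emph{$k$-superpattern} if it contains all $k!$ patterns of length $k$, and we let $\operatorname{sp}(k)$ be the least length of a $k$-superpattern.

Arratia \cite{Arratia} observed that $(e^{-2}-o(1))k^2\le\operatorname{sp}(k)\le k^2$. Eriksson, Eriksson, Linusson and W\"astlund \cite{EELW} lowered the upper bound to $(2/3+o(1))k^2$ and conjectured that $\operatorname{sp}(k)=(1/2+o(1))k^2$. Miller \cite{Miller} then proved $\operatorname{sp}(k)\le k(k+1)/2$, which Engen and Vatter \cite{EV} refined to $\lceil(k^2+1)/2\rceil$. Chroman, Kwan and Singhal \cite{CKS} raised the lower bound to $1.000076\,k^2/e^2$ for large $k$.

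A competing prediction concerns the uniformly random permutation $\sigma_n$ of length $n$. It needs length $(1/4+o(1))k^2$ to contain the increasing pattern of length $k$ \cite{LS,VK}. Alon conjectured (see \cite{Arratia,HK}) that no pattern needs more: for each fixed $\varepsilon>0$ and $n\ge(1/4+\varepsilon)k^2$, the permutation $\sigma_n$ should be a $k$-superpattern with high probability. The strongest earlier result known to us is the following.

\begin{theorem}[He and Kwan \cite{HK}]\label{thm:HK}
If $n\ge2000k^2\log\log k$, then with high probability $\sigma_n$ is a $k$-superpattern.
\end{theorem}

Recently, Altschuler, Dubroff and Tikhomirov \cite{ADT} studied online embeddings of one prescribed pattern. They record that Alon's conjecture was open even in this weaker, single-pattern form.

Our main result removes the factor $\log\log k$ from Theorem~\ref{thm:HK}. Its constant is smaller than $1/2$, so it also improves on the explicit constructions and disproves the conjecture of Eriksson, Eriksson, Linusson and W\"astlund.

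\begin{theorem}\label{thm:main}
If $n\ge0.4992k^2$, then with high probability $\sigma_n$ is a $k$-superpattern. In particular, $\operatorname{sp}(k)\le\lceil0.4992k^2\rceil$ for all large $k$.
\end{theorem}

Our second result disproves Alon's conjecture, including its single-pattern form.

\begin{theorem}\label{thm:lower}
There are a constant $\delta>0$ and patterns $\pi_k$ of length $k$ such that, if $n\le(1/4+\delta)k^2$, then with high probability $\sigma_n$ does not contain $\pi_k$.
\end{theorem}

The proof of Theorem~\ref{thm:main} adapts an idea from the work of Shu, Wu and Xue \cite{SWX} on unique subhypergraphs. They choose a sparse pattern that has little overlap with its images under vertex permutations, so that these images appear in a random host almost independently. We use the same principle with translations of the plane. We divide the embedding of a permutation into tasks, each of which depends on at most $k^{1/4}$ unit squares in a host of area $\Theta(k^2)$. Such a sparse set is disjoint from almost all of its translates. It follows that every possible task fails at very few translates, and hence that every permutation has a translate at which all of its tasks succeed. Shifted attempts also appear in \cite{HK}, where the shifts are vertical and each attempt handles a long pattern.

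Overlap is also responsible for Theorem~\ref{thm:lower}. In a region between two staircases, the patterns $12$ and $21$ fit equally often on average, but the copies of $21$ cluster, so $21$ is less likely to appear. We show that this loss accumulates linearly along a direct sum of many copies of $1324$.

\paragraph{Paper organization.}
Section~2 passes to a Poisson model and proves the lemma on sparse translates. Section~3 deduces Theorem~\ref{thm:main} from the existence of an embedding controlled by sparse tests, and Section~4 constructs this embedding. Theorem~\ref{thm:lower} is proved in Section~5, and Section~6 lists some remaining questions.

\paragraph{Notation, terminology and preliminaries.}
An event holds with high probability if its probability tends to $1$ as $k\to\infty$. Logarithms are natural, $x_+=\max\{x,0\}$, and $|S|$ is the area of a planar region $S$. All Poisson processes have intensity $1$, and all rectangles are axis-parallel.

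A finite planar set with distinct coordinates defines a permutation, obtained by reading the relative heights from left to right. If this permutation is $\pi$, the set is a \emph{copy} of $\pi$. The direct sum $\rho\oplus\pi$ is formed by placing a copy of $\pi$ above and to the right of a copy of $\rho$. We write $\pi^{\oplus j}$ for the direct sum of $j$ copies of $\pi$, and $\id_m=1^{\oplus m}$.

We use two classical results. One is the theorem of Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK}: the length of the longest increasing sequence of Poisson points in $(0,s)^2$, divided by $s$, tends to $2$ in probability and in mean. The other is Kingman's theorem \cite{Kingman}: if $(N_{s,t})_{0\le s<t}$ is a non-negative, stationary, ergodic and superadditive array with $\E N_{0,t}=O(t)$, then $N_{0,t}/t$ tends almost surely to $\sup_t\E N_{0,t}/t$.

\section{A Poisson Reformulation}

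\begin{lemma}\label{lem:poisson}
Fix $\varepsilon>0$. Let $\Pi_k$ be a set of patterns and let $Q_k$ be a rectangle, with $|Q_k|\to\infty$. If a Poisson process on $Q_k$ contains all members of $\Pi_k$ with high probability, then so does $\sigma_n$ for $n\ge(1+\varepsilon)|Q_k|$. If it misses some member with high probability, then so does $\sigma_n$ for $n\le(1-\varepsilon)|Q_k|$.
\end{lemma}

\begin{proof}
Take a sequence of independent uniform points of $Q_k$. The first $n$ points define $\sigma_n$. The first $N$ points form a Poisson process, where $N$ is an independent Poisson variable of mean $|Q_k|$. With high probability $N=(1+o(1))|Q_k|$, and containment is preserved by adding points.
\end{proof}

Next we record a standard form of the spatial Markov property.

\begin{lemma}\label{lem:markov}
Let $\Omega$ have finite area. Assign measurably to each finite $X\subseteq\Omega$ a set $Z(X)\subseteq\Omega$, in such a way that $Z(X')=Z(X)$ whenever $X'$ and $X$ agree outside $Z(X)$. Let $\cP$ be a Poisson process on $\Omega$. Then $\cP\setminus Z(\cP)$ determines $Z(\cP)$, and conditionally on it, $\cP\cap Z(\cP)$ is a Poisson process on $Z(\cP)$.
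\end{lemma}

\begin{proof}
Let $\nu$ be the measure on finite subsets of $\Omega$ that is given on $m$-sets by $dx_1\cdots dx_m/m!$. The law of $\cP$ is $e^{-|\Omega|}\nu$, and for $f\ge0$ we have
\[
 \int\sum_{A\subseteq X}f(A,X\setminus A)\,d\nu(X)=\iint f(A,A')\,d\nu(A)\,d\nu(A').
\]
By the hypothesis, each $X$ has exactly one partition $X=A\cup A'$ with $A\cap Z(A)=\emptyset$ and $A'\subseteq Z(A)$. It has $A=X\setminus Z(X)$ and $Z(A)=Z(X)$. For $X=\cP$, the law of $(A,A')$ is therefore
\[
 e^{-|\Omega|}\,\mathbf 1_{\{A\cap Z(A)=\emptyset\}}\,\mathbf 1_{\{A'\subseteq Z(A)\}}\,d\nu(A)\,d\nu(A'),
\]
which gives the stated conditional law.
\end{proof}

We now come to the overlap estimate. Let $(\xi_z)_{z\in\mathbb Z^2}$ be independent and identically distributed. A \emph{test} is an event $E$ determined by $(\xi_z)_{z\in F}$ for a specified finite non-empty set $F$, its \emph{support}. For $v\in\mathbb Z^2$, let $E+v$ be the event that $(\xi_{z+v})_z$ satisfies $E$. We call $E$ \emph{sparse} if
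\[
 |F|\le k^{1/4}\qquad\text{and}\qquad\Prob[E]\le k^{-3}.
\]
The proof below uses the disjointness argument of Erd\H{o}s and Tetali \cite{ET}.

\begin{lemma}\label{lem:overlap}
Let $\cE$ be a family of at most $\exp(k^{1/4})$ sparse tests. With high probability, for every $E\in\cE$ there are at most $k^{3/4}$ vectors $v\in\{0,\dots,k-1\}^2$ for which $E+v$ occurs.
\end{lemma}

\begin{proof}
Put $r=\lfloor k^{1/4}\rfloor+1$. Translates with pairwise disjoint supports are independent. Hence the probability that $r$ such translates of some $E\in\cE$ all occur is at most
\[
 |\cE|\,k^{2r}k^{-3r}\le(e/k)^r=o(1).
\]
Suppose this does not happen, and fix $E\in\cE$ with support $F$. Among the translates of $E$ that occur, take a maximal family with pairwise disjoint supports. It has at most $k^{1/4}$ members, and the support of each occurring translate meets the support of a member. Since $F+v$ meets $F+v'$ only if $v'-v\in F-F$, each member accounts for at most $|F|^2\le k^{1/2}$ translates.
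\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Throughout Sections~3 and~4, put
\[
 \alpha=0.7065,\qquad B=10^5.
\]
Let $\cP$ be a Poisson process on the plane. For $z\in\mathbb Z^2$, the variable $\xi_z$ consists of two parts. The first is the set $(\cP-z)\cap[0,1)^2$. The second is an independent \emph{auxiliary} Poisson process on $[0,\infty)\times[0,1)$, whose only purpose is to keep our embedding procedure defined when it runs out of room.

\begin{proposition}\label{prop:tests}
For all large $k$ there is a family $\cE$ of at most $\exp(k^{1/4})$ sparse tests with the following property. Every pattern $\pi$ of length $k$ has a subfamily $\cE_\pi\subseteq\cE$ of at most $k$ tests such that, almost surely, if none of them occurs, then $\cP$ has a copy of $\pi$ in
\[
 [0,(\alpha^2B+4)k]\times[0,\lceil k/B\rceil].
\]
\end{proposition}

The proposition is proved in Section~4. We first deduce the main theorem from it.

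\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that the conclusion of Lemma~\ref{lem:overlap} holds for $\cE$, and let $\pi$ be any pattern of length $k$. Consider the vectors
\[
 v\in\{0,\dots,k-1\}\times\{0,\dots,\lfloor k/B^2\rfloor\}.
\]
There are at least $k^2/B^2$ of them. For at most $k^{7/4}$ of them, some $E+v$ with $E\in\cE_\pi$ occurs. So for large $k$ there is a vector $v$ for which none occurs. Proposition~\ref{prop:tests}, translated by $v$, gives a copy of $\pi$ in
\[
 Q=[0,(\alpha^2B+5)k]\times[0,\,k/B+k/B^2+1].
\]
Thus with high probability $\cP\cap Q$ contains every pattern of length $k$. Since $\alpha^2=0.49914225$, for large $k$ we have
\[
 |Q|=\left(\alpha^2+\frac5B\right)\left(1+\frac1B\right)k^2+O(k)<0.499198k^2.
\]
Lemma~\ref{lem:poisson} now gives the theorem.
\end{proof}

\section{Embeddings Controlled by Sparse Tests}

We place the points of a pattern one at a time, and we begin by describing a single step.

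A \emph{search} scans a Poisson process on $(0,\infty)\times(0,1)$ along a fixed, continuously increasing family of regions. It stops at the first point $(T,Y)$ that it meets. By the strong Markov property, the process outside the scanned region is still Poisson, conditionally on the outcome. In the next lemma, $a$ and $b$ are the numbers of points that must later be placed below and above the selected one.

For $a,b\ge1$ we use an online threshold rule. Rules of this kind were studied by Samuels and Steele \cite{SS} for increasing patterns, and by Altschuler, Dubroff and Tikhomirov \cite{ADT}, through a dynamic program, for general patterns. When only one of $a,b$ is positive we look ahead, as in the classical greedy construction of increasing subsequences (see \cite{Kingman}).

\begin{lemma}\label{lem:search}
There are numbers $\Phi_0=0$ and $1\le\Phi_m\le\alpha^2(m+1)^2$ for $m\ge1$ such that, for all integers $a,b\ge0$, some search has the following properties.
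\begin{enumerate}
\item[(i)] $\displaystyle\E\left[T+\frac{\Phi_a}{Y}+\frac{\Phi_b}{1-Y}\right]\le\Phi_{a+b+1}$.
\item[(ii)] The random variable in (i) has finite moments of all orders.
\item[(iii)] The scanned region avoids $(T,\infty)\times(0,Y)$ if $a\ge1$, and it avoids $(T,\infty)\times(Y,1)$ if $b\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c=0.4311$ and $M(s)=s+cs^{-1/3}$. On $[1,\infty)$ we have $0<M'<1$. Put $s_0=0$, $s_1=1$ and $s_2=\sqrt3$. For $m\ge3$, define $s_m>1$ by $M(s_m)=\alpha(m+1)$. Set $\Phi_m=s_m^2$; these numbers satisfy the stated bounds. Direct evaluation gives
\[
 M(\sqrt3)<2.092<3\alpha,\quad M(2.508)<2.8254<4\alpha<M(2.51),\quad M(3.24)<3.5314<5\alpha.
\]
Consequently,
\begin{equation}\label{eq:s}
 M(s_m)\le\alpha(m+1)\ \text{ for }m\ge2,\qquad 2.508<s_3<2.51,\qquad s_4>3.24.
\end{equation}
In particular $\Phi_3>6.29$. Since $M'<1$, we also have $s_{m+1}\ge s_m+\alpha$ for $m\ge3$.

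By reflection we may assume that $a\le b$. Write
\[
 p=s_a,\qquad q=s_b,\qquad s_*=s_{a+b+1},\qquad V(y)=\frac{p^2}{y}+\frac{q^2}{1-y}.
\]
If $a=b=0$, take the leftmost point. Then $T$ is exponential with mean $1=\Phi_1$.

\paragraph{Case 1: $a=0$ and $b\ge1$.}
Select the point $(t,y)$ minimizing $t+V(y)$, by scanning the sublevel sets of this function. Since $V$ is increasing, a scanned location with $y>Y$ has $t<T$. This gives (iii).

The region $\{t+V(y)\le q^2(1+z)\}$ has area $q^2(z-\log(1+z))$. Thus $T+V(Y)=q^2(1+Z)$, where $W=q^2(Z-\log(1+Z))$ is exponential with mean $1$. For $w\ge0$, the inequality $e^w\ge1+w+w^2/2$ shows that $z=w+w^2/2$ satisfies $z-\log(1+z)\ge w^2/2$. Taking $w=\sqrt{2W}/q$, we obtain
\[
 T+V(Y)\le q^2+q\sqrt{2W}+W.
\]
This proves (ii). As $\E\sqrt{2W}=\sqrt2\,\Gamma(3/2)<1.254$, it also gives
\[
 \E[T+V(Y)]\le q^2+1.254q+1.
\]
For $b=2$ the right-hand side is less than $6.18<\Phi_3$. For $b=3$ it is less than $10.45<3.24^2<\Phi_4$. For $b\ge4$ we have $q>3.24$, so it is at most $(q+\alpha)^2\le\Phi_{b+1}$. Finally, for $b=1$ the exact expectation is
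\[
 1+\int_0^\infty(1+z)e^{-z}\,dz=3=\Phi_2.
\]

\paragraph{Case 2: $a=b=1$.}
Take the leftmost point with height in $[1/5,4/5]$. Properties (ii) and (iii) are immediate, and
\[
 \E[T+V(Y)]=\tfrac53(1+2\log4)<6.288<\Phi_3.
\]

\paragraph{Case 3: $a\ge1$ and $b\ge2$.}
Take the leftmost point with height in $I=\{y:V(y)\le s_*^2\}$. We shall prove that
\begin{equation}\label{eq:area}
 \int_0^1(s_*^2-V(y))_+\,dy\ge1.
\end{equation}
Then $I$ is a compact subinterval of $(0,1)$ of some length $\ell>0$, so (ii) and (iii) hold. Moreover $\E[T+V(Y)]=(1+\int_IV)/\ell\le s_*^2$, which is (i).

For $v\ge0$ put $\varphi(v)=\sqrt{p^2+v^2}+\sqrt{q^2+v^2}$. The strictly convex function $V$ has minimum $\varphi(0)^2$, and it takes the value $\varphi(v)^2$ at $y=(\sqrt{p^2+v^2}\pm v)/\varphi(v)$. Hence $\{V\le\varphi(v)^2\}$ has length $2v/\varphi(v)$. Integrating over the levels gives
\[
 \int_0^1(s_*^2-V(y))_+\,dy
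 =4\int_{\{v\ge0:\,\varphi(v)\le s_*\}}v\varphi'(v)\,dv
 =4\int_0^\infty(s_*-\varphi(v))_+\,dv.
\]
So \eqref{eq:area} holds provided that, for some $u>0$,
\begin{equation}\label{eq:u}
 s_*\ge\frac1{4u}+\frac1u\int_0^u\varphi(v)\,dv.
\end{equation}

\paragraph{The range $a\ge2$.}
Put $w=1/p+1/q$, so that $\varphi(v)\le p+q+wv^2/2$. With $u=(3/(4w))^{1/3}$, the right-hand side of \eqref{eq:u} is at most $p+q+d$, where
\[
 d=(9w/128)^{1/3}<0.41275\,w^{1/3}.
\]
Let $x=(p/(p+q))^{1/3}$, $z=(q/(p+q))^{1/3}$ and $t=\sqrt{xz}$. Then $x^3+z^3=1$ and $t\le2^{-1/3}$. By the Cauchy--Schwarz inequality,
\[
 (1-x)(1-z)=\frac{x^3z^3}{(1+x+x^2)(1+z+z^2)}
 \le\left(\frac{t^3}{1+t+t^2}\right)^2\le(1-2^{-1/3})^2<0.04256.
\]
Since $0.95744c>0.41275$, it follows that
\[
 c\left(p^{-1/3}+q^{-1/3}-(p+q)^{-1/3}\right)=cw^{1/3}\bigl(1-(1-x)(1-z)\bigr)>d.
\]
Together with \eqref{eq:s}, this yields
\[
 M(p+q+d)\le M(p)+M(q)\le\alpha(a+b+2)=M(s_*).
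\]
As $M$ is increasing, \eqref{eq:u} holds.

\paragraph{The range $a=1$.}
Take $u=0.85$. Using $\sqrt{1+v^2}\le1+v^2/2-v^4/8+v^6/16$, we bound the right-hand side of \eqref{eq:u} by
\[
 1+q+\frac1{4u}+\frac{u^2}6-\frac{u^4}{40}+\frac{u^6}{112}+\frac{u^2}{6q}
 \le q+1.4049+\frac{0.1205}q=:s'.
\]
If $b=2$, then $s'<3.21<s_4$, as required. If $b\ge3$, then $q>2.5$. By convexity of $x^{-4/3}$,
\[
 c\left(q^{-1/3}-(q+1.4)^{-1/3}\right)=\frac c3\int_q^{q+1.4}x^{-4/3}\,dx\ge0.2(q+0.7)^{-4/3}.
\]
Splitting the last expression into three equal parts and applying the AM--GM inequality, we get
\[
 0.0081+0.2(q+0.7)^{-4/3}\ge\frac{4(0.0081/15^3)^{1/4}}{q+0.7}>\frac{0.157}{1.28q}>\frac{0.1205}q.
\]
Therefore
\[
 M(s')\le s'+c(q+1.4)^{-1/3}\le M(q)+1.413=M(q)+2\alpha=M(s_*).
\]
So $s'\le s_*$, and \eqref{eq:u} holds in this range too.
\end{proof}

It remains to schedule the searches so that each depends on few others. We do this with a bounded number of randomly assigned rounds, in the spirit of the local algorithms of Nguyen and Onak \cite{NO}.

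\begin{proof}[Proof of Proposition \ref{prop:tests}]
Put
\[
 R=B^3,\qquad L=\lfloor k^{1/(5R+10)}\rfloor,\qquad K=\lceil k/B\rceil.
\]
Fix a pattern $\pi$ of length $k$. The implicit constants below may depend on $B$, but not on $k$ or $\pi$.

Divide the values $1,\dots,k$ into $K$ consecutive \emph{blocks} of size $B$. Divide the positions $1,\dots,k$ into consecutive \emph{segments} of size $L$. The last block and the last segment may be shorter. A segment $J$ \emph{meets} a block if $\pi(i)$ lies in that block for some $i\in J$. The $j$th block is given the \emph{band} of heights $[j-1,j)$.

Assign to each segment a \emph{round} in $\{1,\dots,R\}$. Call a block \emph{spoiled} if two distinct segments of the same round meet it. Under a uniformly random assignment, a block is spoiled with probability at most $\binom B2/R\le1/B$. We may therefore fix an assignment with at most $K/B$ spoiled blocks.

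Each segment $J$ is given a \emph{window} $[w_J,w_J+\ell_J)$ of the horizontal axis. The windows are consecutive, start at $0$, and follow the order of the segments. Their positive integer lengths $\ell_J$ will be chosen below. In the band $[j-1,j)$, the segment $J$ uses the points of $\cP$ in its window, continued to the right by the auxiliary process of $\xi_{(w_J+\ell_J-1,\,j-1)}$. This gives a Poisson process on $[w_J,\infty)\times[j-1,j)$, and these processes are independent for distinct pairs $(J,j)$.

\paragraph{The procedure.}
We maintain disjoint open intervals of heights, called \emph{gaps}. Each gap holds a non-empty set of consecutive unplaced values. Initially, the values of an unspoiled block are held by one gap, the interior of its band. The band of a spoiled block is cut into intervals of length $1/B$, and its values receive one interval each, in increasing order.

Process the segments in order of their rounds, and from left to right within a round. For a segment $J$, start with $x=w_J$ and treat the positions $i\in J$ in increasing order, as follows. Suppose that $\pi(i)$ is held by the gap $(y,y+g_i)$, together with $a_i$ smaller and $b_i$ larger values. The area-preserving map
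\[
 (x',y')\mapsto\bigl(g_i(x'-x),\,(y'-y)/g_i\bigr)
\]
takes $(x,\infty)\times(y,y+g_i)$ to $(0,\infty)\times(0,1)$. Apply the search of Lemma~\ref{lem:search} with parameters $a_i,b_i$ to the image of the process used by $J$, and let $(T_i,Y_i)$ be its outcome. Put $t_i=T_i/g_i$, place $\pi(i)$ at $(x+t_i,\,y+g_iY_i)$, and increase $x$ by $t_i$. Split the gap at the new height. Its lower part holds the $a_i$ smaller values, its upper part holds the $b_i$ larger values, and a part holding no value is discarded.

\begin{claim}\label{claim:law}
The law of $(t_1,\dots,t_k)$ does not depend on the windows. The families of variables $t_i$ belonging to different blocks are independent, and $\E t_i^r=O_r(1)$ for every positive integer $r$. Moreover,
\[
 \sum_{i=1}^k\E t_i\le K\alpha^2(B+1)^2+KB.
\]
\end{claim}

\begin{proof}
The numbers $a_i,b_i$ depend only on $\pi$ and the rounds. By Lemma~\ref{lem:search}(iii), no part of a current gap to the right of $x$ has been scanned in the processes of the current segment. Hence the pairs $(T_i,Y_i)$ are independent, with laws determined by $(a_i,b_i)$.

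In a spoiled block, $g_i=1/B$. In an unspoiled block, $g_i$ is a product of at most $B$ factors coming from distinct earlier steps $j$ of that block. Each factor is either $Y_j$ with $a_j\ge1$, or $1-Y_j$ with $b_j\ge1$. This proves the assertions about the law and independence. The moment bound follows from Lemma~\ref{lem:search}(ii), since only finitely many pairs $(a,b)$ occur.

Give a gap of length $g$ holding $m$ values the potential $\Phi_m/g$. By Lemma~\ref{lem:search}(i), $\E t_i$ is at most the expected decrease in total potential at step $i$. The final potential is $0$. The initial potential is at most $\alpha^2(B+1)^2$ for each unspoiled block and at most $B^2$ for each spoiled block. This gives the last assertion.
\end{proof}

We now set
\[
 \ell_J=\Bigl\lceil\sum_{i\in J}\E t_i\Bigr\rceil+L.
\]
By Claim~\ref{claim:law}, $\ell_J=O(L)$, and for large $k$,
\[
 \sum_J\ell_J\le K\alpha^2(B+1)^2+KB+(L+1)\lceil k/L\rceil\le(\alpha^2B+4)k.
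\]
Let $E_J$ be the event that $\sum_{i\in J}t_i\ge\ell_J$, and let $\cE_\pi$ consist of these events. If none of them occurs, then every selected point lies in the window of its segment, and so belongs to $\cP$. The horizontal order of the selected points is the order of their positions, and their vertical order is the order of their values. They therefore form a copy of $\pi$ in the required rectangle.

\begin{claim}
For large $k$, every $E_J$ is a sparse test, and $\cE=\bigcup_\pi\cE_\pi$ has at most $\exp(k^{1/4})$ members.
\end{claim}

\begin{proof}
Group the terms of $X=\sum_{i\in J}(t_i-\E t_i)$ by blocks. By Claim~\ref{claim:law}, $X$ is then a sum of at most $L$ independent centred variables with bounded moments of each order. In the expansion of $\E X^{2r}$, a term vanishes if some variable occurs in it exactly once. Hence $\E X^{2r}=O_r(L^r)$. For a sufficiently large constant $r$, Markov's inequality gives
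\[
 \Prob[E_J]\le\Prob[X\ge L]=O_r(L^{-r})\le k^{-3}.
\]

The run of a segment is determined by its own processes and by the runs of the previously processed segments that share an unspoiled block with it. There are at most $BL$ such segments. By the definition of an unspoiled block, they all belong to strictly earlier rounds. Iterating, we find that $E_J$ is determined by the processes of a set $\mathcal C_J$ of at most $(BL)^R$ segments. Each segment uses at most $L$ bands in a window of length $O(L)$. Thus $E_J$ has a support of size $O(L^{R+2})=O(k^{1/5})$, and it is sparse.

Finally, $E_J$ is specified by $J$ and the following data for each segment in $\mathcal C_J$: its positions, their values, its round, its window, and which of the blocks that it meets are spoiled. These data consist of $O(k^{1/5})$ integers of size $O(k)$. So, as $\pi$ and $J$ vary, there are at most $\exp(O(k^{1/5}\log k))\le\exp(k^{1/4})$ different tests.
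\end{proof}

The family $\cE$ therefore has all the properties stated in Proposition~\ref{prop:tests}.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}

For a pattern $\pi$, let $H(\pi)$ be the infimum of all $s>0$ such that $\cP\cap(0,s)^2$ contains $\pi$, and put $h(\pi)=\E H(\pi)$. This is finite, because the unit squares along the diagonal contain $\pi$ independently with a fixed positive probability. We allow the empty pattern, for which $h=0$.

\begin{proposition}\label{prop:gain}
There is a constant $c_1>0$ such that, for all patterns $\rho$ and $\omega$,
\[
 h(\rho\oplus1324\oplus\omega)-h(\rho\oplus1234\oplus\omega)
 \ge c_1\left(h(\rho\oplus1\oplus\omega)-h(\rho\oplus\omega)-\frac14\right)_+.
\]
\end{proposition}

We first show how the theorem follows. The passage from a local comparison to a strict inequality between growth rates is in the spirit of van den Berg and Kesten \cite{BK}.

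\begin{proof}[Proof of Theorem \ref{thm:lower}]
Fix a non-empty pattern $\tau$, and let $N_{s,t}$ be the largest $j$ such that $\cP\cap(s,t)^2$ contains $\tau^{\oplus j}$. This array is stationary, ergodic and superadditive. It is bounded by the length of the longest increasing sequence in the same square. By Kingman's theorem, $N_{0,t}/t$ tends almost surely to a positive finite constant. Hence $H(\tau^{\oplus j})/j$ tends almost surely to the reciprocal constant, which we call $\gamma_\tau$. The convergence also holds in mean, since the diagonal unit squares bound $H(\tau^{\oplus j})$ by a sum of $j$ independent, identically distributed geometric variables. By \cite{LS,VK}, $\gamma_1=1/2$.

We claim that $\gamma_{1324}>2$. Put $f(j,m)=h(1324^{\oplus j}\oplus\id_m)$. Proposition~\ref{prop:gain} gives
\begin{equation}\label{eq:step}
 f(j+1,m)-f(j,m+4)\ge c_1\bigl(f(j,m+1)-f(j,m)-1/4\bigr)_+.
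\end{equation}
The right-hand side is non-negative and $f$ is non-decreasing in $m$, so
\[
 f(0,4j+m)\le f(j,m)\le f(j+\lceil m/4\rceil,0).
\]
Suppose that $\gamma_{1324}\le2$. Then, as $r\to\infty$, we have uniformly for $0\le j,m\le5r$ that
\begin{equation}\label{eq:linear}
 f(j,m)=2j+m/2+o(r).
\end{equation}
Sum \eqref{eq:step} over $0\le j<r$ and $4r\le\ell<5r$, with $m=\ell-4j-4$. The left-hand side telescopes in $j$, and by \eqref{eq:linear} its sum is
\[
 \sum_{\ell=4r}^{5r-1}\bigl(f(r,\ell-4r)-f(0,\ell)\bigr)=o(r^2).
\]
After we drop the positive part, the right-hand side telescopes in $\ell$. Its sum is thus at least
\[
 c_1\sum_{j=0}^{r-1}\left(f(j,5r-4j-4)-f(j,4r-4j-4)-\frac r4\right)=\left(\frac{c_1}4+o(1)\right)r^2.
\]
This contradiction proves the claim.

Let $\pi_k=1324^{\oplus\lfloor k/4\rfloor}\oplus\id_{k-4\lfloor k/4\rfloor}$. Choose $\delta>0$ and $\beta>0$ with $1/4+\delta<\beta^2<(\gamma_{1324}/4)^2$. With high probability $H(\pi_k)>\beta k$, and Lemma~\ref{lem:poisson} gives the theorem.
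\end{proof}

To prove Proposition~\ref{prop:gain}, we describe the room left for the middle term of a direct sum. Order the plane coordinatewise, and write $z<z'$ if both coordinates increase strictly. A \emph{skew region} is a bounded set $S=U\cap D$, where $U$ is an open up-set and $D$ is an open down-set. A copy of a pattern \emph{fits} in $S$ if its bounding box lies in $S$. Equivalently, the lower left corner of the box lies in $U$ and its upper right corner lies in $D$. Let $\av_\pi(S)$ be the probability that no copy of $\pi$ in a Poisson process fits in $S$. For the empty pattern, put $\av_\emptyset(S)=\mathbf 1_{\{S=\emptyset\}}$.

Given a point set $X$, let $U^\rho(X)$ be the set of all $z$ for which some copy of $\rho$ in $X$ has its lower left corner in $U$ and all its points less than $z$. We call such a copy a \emph{witness} for $z$. Symmetrically, let $D_\omega(X)$ be the set of all $z$ for which some copy of $\omega$ in $X$ has its upper right corner in $D$ and all its points greater than $z$. For empty patterns these sets are $U$ and $D$. In every case they are an open up-set contained in $U$ and an open down-set contained in $D$.

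\begin{lemma}\label{lem:split}
Let $\cP'$ and $\cP''$ be independent Poisson processes on the plane. For every skew region $U\cap D$ and all, possibly empty, patterns $\rho,\tau,\omega$,
\[
 \av_{\rho\oplus\tau\oplus\omega}(U\cap D)=\E\,\av_\tau\bigl(U^\rho(\cP')\cap D_\omega(\cP'')\bigr).
\]
\end{lemma}

\begin{proof}
We first show that, for every pattern $\pi$,
\begin{equation}\label{eq:forward}
 \av_{\rho\oplus\pi}(U\cap D)=\E\,\av_\pi\bigl(U^\rho(\cP')\cap D\bigr).
\end{equation}
We may assume that $\rho$ is non-empty. The set $Z(X)=U^\rho(X)\cap D$ depends only on the points of $X$ in $\Omega=U\cap D$. We check the hypothesis of Lemma~\ref{lem:markov}. Let $X'$ agree with $X$ outside $Z(X)$.

For $z\in Z(X)$, choose a witness in $X$ whose upper right corner is minimal. It has no point in $Z(X)$, since a witness for that point would be a witness for $z$ with a smaller corner. So it lies in $X'$, and $z\in Z(X')$. Conversely, a witness in $X'$ for a point $z\in Z(X')$ either lies in $X$ or contains a point of $Z(X)$. In both cases $z\in Z(X)$.

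If $\pi$ is non-empty, a copy of $\rho\oplus\pi$ in $X$ fits in $\Omega$ if and only if a copy of $\pi$ in $X$ fits in $Z(X)$. If $\pi$ is empty, the corresponding condition is $Z(X)\ne\emptyset$, because $D$ is open. Lemma~\ref{lem:markov} now gives \eqref{eq:forward}.

Apply \eqref{eq:forward} with $\pi=\tau\oplus\omega$. Then, for each fixed value of $U^\rho(\cP')$, remove $\omega$ by the same identity rotated through a half-turn.
\end{proof}

The comparison of $12$ with $21$ in the next proof is due to Jel\'inek in the setting of transversals of skew shapes; see \cite{JK}. We need a quantitative form of it.

\begin{lemma}\label{lem:skew}
Every skew region $S$ satisfies $\av_{1324}(S)\ge\av_{1234}(S)$. Moreover, there is a constant $c_0>0$ such that, if $S$ contains a square of side $1/8$, then
\[
 \av_{1324}(S)-\av_{1234}(S)\ge c_0e^{-2|S|}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split} with $\rho=\omega=1$, the difference equals $\E[\av_{21}(S')-\av_{12}(S')]$, where
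\[
 S'=\{z:\ z'<z<z''\text{ for some }z'\in\cP'\cap S\text{ and }z''\in\cP''\cap S\}.
\]
Fix $S'$ and take a third Poisson process on it. Condition on the set of its horizontal coordinates and on the set of its vertical coordinates. The process is then uniform over the \emph{admissible} matchings between these two sets, namely those whose points all lie in $S'$.

Every increasing pair of points of $S'$ fits in $S'$. So at most one admissible matching, the decreasing one, has no fitting copy of $12$. On the other hand, an admissible matching with the fewest inversions has no fitting copy of $21$. Indeed, replacing such a copy by the other two corners of its box would give an admissible matching with fewer inversions. The conditional probability of having no fitting $21$ is therefore always at least that of having no fitting $12$. This proves the first assertion.

Call the coordinate sets \emph{special} if each has three elements and, of the nine points they determine, exactly the lower left and the upper right lie outside $S'$. The admissible matchings are then $231$, $312$ and $321$. Each of the first two has one fitting $12$ and no fitting $21$. The third has two overlapping fitting copies of $21$ and no $12$. So for special coordinate sets the two conditional probabilities differ by $1/3$.

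Now let $Q\subseteq S$ be a square of side $1/8$. Divide it into a $7\times7$ grid of cells of area $\eta=56^{-2}$, indexed from the lower left. With probability $\eta^4e^{-2|S|}$, the set $\cP'\cap S$ consists of one point in each of the cells $(1,3)$ and $(3,1)$, and $\cP''\cap S$ consists of one point in each of $(5,7)$ and $(7,5)$. In that event $S'\subseteq Q$. Moreover, among the nine cells with both indices even, $S'$ avoids $(2,2)$ and $(6,6)$ and contains the other seven. With conditional probability at least $\eta^3e^{-1}$, the third process consists of one point in each of $(2,6)$, $(4,4)$ and $(6,2)$. Its coordinate sets are then special. So we may take $c_0=\eta^7/(3e)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gain}]
Let $U=(0,\infty)^2$ and $D=(-\infty,0)^2$, and for $s>0$ put
\[
 S_s=U^\rho(\cP')\cap\bigl(D_\omega(\cP'')+(s,s)\bigr).
\]
By Lemma~\ref{lem:split} and translation invariance, for every pattern $\tau$,
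\begin{equation}\label{eq:h}
 h(\rho\oplus\tau\oplus\omega)=\int_0^\infty\av_{\rho\oplus\tau\oplus\omega}\bigl((0,s)^2\bigr)\,ds=\E\int_0^\infty\av_\tau(S_s)\,ds.
\end{equation}
The regions $S_s$ increase with $s$. Let $\theta=\inf\{s:S_s\ne\emptyset\}$. Taking $\tau$ empty in \eqref{eq:h} gives $\E\theta=h(\rho\oplus\omega)<\infty$. Since $\av_1(S)=e^{-|S|}$, taking $\tau=1$ then gives
\[
 h(\rho\oplus1\oplus\omega)-h(\rho\oplus\omega)=\E\int_\theta^\infty e^{-|S_s|}\,ds.
\]

If $z\in S_{s'}$ and $s>s'$, then $z+[0,s-s']^2\subseteq S_s$. Hence $|S_s|\ge(s-\theta)^2$ for $s>\theta$, and $S_s$ contains a square of side $1/8$ for $s>\theta+1/8$. For every $A\ge0$ we have
\[
 e^{-A}\le256e^{-2A}+\tfrac1{16}e^{-A/2},
\]
as one sees by comparing $e^{-A}$ with $1/256$. Since $\int_0^\infty e^{-t^2/2}\,dt<2$, it follows that
\[
 h(\rho\oplus1\oplus\omega)-h(\rho\oplus\omega)\le\frac18+\frac18+256\,\E\int_{\theta+1/8}^\infty e^{-2|S_s|}\,ds.
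\]
On the other hand, \eqref{eq:h} and Lemma~\ref{lem:skew} give
\[
 h(\rho\oplus1324\oplus\omega)-h(\rho\oplus1234\oplus\omega)\ge c_0\,\E\int_{\theta+1/8}^\infty e^{-2|S_s|}\,ds\ge0.
\]
The proposition follows with $c_1=c_0/256$.
\end{proof}

\section{Concluding remarks}

Let $n(k)$ be the least $n$ for which $\sigma_n$ is a $k$-superpattern with probability at least $1/2$. Theorems~\ref{thm:main} and~\ref{thm:lower} show that
\[
 \frac14<\liminf_{k\to\infty}\frac{n(k)}{k^2}\le\limsup_{k\to\infty}\frac{n(k)}{k^2}\le0.4992.
\]
We do not know whether $n(k)/k^2$ converges, or whether $\operatorname{sp}(k)=(1+o(1))n(k)$.

We do not expect the constant $0.4992$ to be close to the truth. It comes from Lemma~\ref{lem:search}, where a search looks ahead only if one side of the new point will never be used again. The passage from one pattern to all patterns, by contrast, costs only an arbitrarily small proportion of the area. Any more efficient embedding controlled by a comparably small family of sparse tests would therefore improve the upper bounds on both $n(k)$ and $\operatorname{sp}(k)$.

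\end{document}
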